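\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{Landau damping for arbitrary data in a vessel with a thermal wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Maxwellian attracts arbitrarily large solutions of the 3D Vlasov--Poisson system for a neutral plasma in a star-shaped vessel with a thermal wall, provided the radius of the vessel is at most $3/4$ of the Debye length. The electric field and the exponential moments of the fluctuation decay pointwise like $t^{-3}$. If the wall reflects diffusely all but an arbitrarily small fraction of the particles, every datum of finite free energy has a solution which converges to the Maxwellian. A bound on the radius is necessary, since every large ball carries non-Maxwellian steady states. The main tool is a virial identity for the square root of the distribution function, which closes exactly at quadratic order.
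\end{abstract}

\maketitle

\section{Introduction and the results of this paper}

The decay of the electric field in a collisionless plasma is well understood near a stable equilibrium, and hardly at all far from it. In this paper we show that a thermal wall can damp the field \textit{whatever the size of the initial data}. We consider $N$ species with charges $q_i\neq0$ in a smooth bounded domain $\Om\subset\R^3$. Their distributions $F_i(t,x,v)\geq0$ solve the Vlasov--Poisson system
\begin{align}
&L_iF_i:=\p_tF_i+v\cdot\nabla_xF_i+q_iE\cdot\nabla_vF_i=0,\qquad F_i|_{t=0}=F_{i,0},\label{V}\\
&E=-\nabla\phi,\qquad-\Delta\phi=\sigma:=\sum_iq_i\int_{\R^3}F_i\dd v-b,\qquad\phi|_{\p\Om}=0,\label{P}
\end{align}
where $b$ is a constant background charge. Let $n(x)$ be the outward normal, $\gamma=\p\Om\times\R^3$ and $\gamma_\pm=\{(x,v)\in\gamma:\pm n\cdot v>0\}$. Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $c_\mu=\sqrt{2\pi}$. The wall absorbs a fraction $\e\in(0,1]$ of the particles, reflects the others diffusely, and emits in balance with given densities $a_i>0$:
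\begin{equation}\label{BC}
F_i=\ell_i\mu\ \text{ on }\gamma_-,\qquad\ell_i=\e a_i+(1-\e)j_i,\qquad j_i=c_\mu\int_{n\cdot v>0}F_i\,\{n\cdot v\}\dd v.
\end{equation}
Throughout we assume that the wall is neutral, and we define its Debye length $\lambda_D$:
\begin{equation}\label{neutral}
\sum_iq_ia_i=b,\qquad\lambda_D:=\Big(\sum_iq_i^2a_i\Big)^{-1/2}.
\end{equation}
Thus $F_i=a_i\mu$, $E=0$ is an equilibrium. The basic examples are electrons on a uniform ion background, and two oppositely charged species with $b=0$. We are interested in the fluctuation $f_i=F_i-a_i\mu$.

For free transport with diffuse reflection, algebraic relaxation rates were obtained in \cite{AG,KLT,Bernou}. Jin and Kim \cite{JK} proved that in a strictly convex domain the exponential moments of the fluctuation are $O(t^{-3}\ln^2t)$, uniformly in $x$. They proposed such bounds as a step toward the Vlasov--Poisson system, and their paper is our starting point. The nonlinear stability theorems with boundaries in \cite{CKL,Kim,JK2,STZ} are perturbative. They use either collisions, or a force or drift which carries the particles to the wall.

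Without a boundary, nonlinear Landau damping is known for small and regular perturbations, both on the torus \cite{MV,BMM} and in the whole space \cite{IPWW,IN}. On the torus it fails for large or rough data, because of BGK waves \cite{BGK,LZ}. For large data in the whole space, the decay estimates of Illner--Rein \cite{IR} and Perthame \cite{Perthame} describe dispersion to vacuum.

The closest earlier work on large data with walls is that of Ben Abdallah and Dolbeault \cite{BD}. They showed that the relative entropy decreases, and deduced that large-time limits have a prescribed trace on the whole boundary. In the collisionless case they identified the limit with the equilibrium only in dimension one, under very strong regularity assumptions and without a rate. The difficulty is that the entropy is dissipated only at the wall, while a large field may trap particles away from the wall forever.

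We prove that this does not happen when the vessel is star-shaped and
\begin{equation}\label{vessel}
x\cdot n(x)\geq0\ \text{ on }\p\Om,\qquad R:=\max_{\bar\Om}|x|\leq\tfrac34\lambda_D.
\end{equation}
To state the results, let $\Psi(z|y)=z\ln(z/y)-z+y$, and define the free energy
\[
\cH(t)=\sum_i\iint_{\Om\times\R^3}\Psi(F_i|a_i\mu)+\frac12\int_\Om|E|^2.
\]

\begin{definition}\label{def:sol}
A \textup{renormalized solution} consists of nonnegative $F_i\in C([0,\infty);L^1(\Om\times\R^3))$, with $\cH$ locally bounded, and of their traces on $\gamma$. We require \eqref{P}, the initial and boundary conditions, and
\begin{equation}\label{green}
\Big[\iint\beta(F_i)\zeta\Big]_0^T+\int_0^T\!\!\int_\gamma\beta(F_i)\zeta\,\{n\cdot v\}=\int_0^T\!\!\iint\beta(F_i)L_i\zeta
\end{equation}
for all $T>0$, all bounded continuous $\beta$ and all $\zeta\in C^1_c([0,T]\times\bar\Om\times\R^3)$. It is a \textup{Gaussian solution} if on each bounded time interval $F_i\leq Ce^{-c|v|^2}$ for some $C,c>0$, in the interior and on $\gamma$.
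\end{definition}

\begin{theorem}\label{thm:rate}
Assume \eqref{vessel} and $\e=1$. Let $0\leq F_{i,0}\leq Ke^{-\theta'|v|^2}$, where $K>0$ is arbitrary and $0<\theta'<1/2$. Then \eqref{V}--\eqref{BC} has a global Gaussian solution. For $0\leq\theta<\theta'$, every Gaussian solution satisfies
\begin{equation}\label{rate}
\|E(t)\|_{L^\infty_x}+\sum_i\Big\|\int_{\R^3}e^{\theta|v|^2}|f_i(t,\cdot,v)|\dd v\Big\|_{L^\infty_x}\leq C(1+t)^{-3}\qquad\text{for all }t\geq0.
\end{equation}
The constant depends on the data only through $K$ and $\theta'$.
\end{theorem}

The same condition on the vessel gives convergence for walls arbitrarily close to pure diffuse reflection, and for unbounded data.

\begin{theorem}\label{thm:diffuse}
Assume \eqref{vessel} and $0<\e\leq1$. For all $F_{i,0}\geq0$ with $\cH(0)<\infty$, there is a global renormalized solution of \eqref{V}--\eqref{BC} such that
\begin{equation}\label{integrated}
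\int_0^\infty\Big(\|E\|_{L^2_x}^2+\sum_i\big\||v|\big(\sqrt{F_i}-\sqrt{a_i\mu}\big)\big\|_{L^2_{x,v}}^2\Big)\dd t\leq\frac C\e\big(1+\cH(0)\big),
\end{equation}
where $C$ is independent of $\e$ and of the data, and
\begin{equation}\label{conv}
\lim_{t\to\infty}\Big(\sum_i\|f_i(t)\|_{L^1_{x,v}}+\|E(t)\|_{L^p_x}\Big)=0\qquad\text{for }1\leq p<2.
\end{equation}
Every Gaussian solution also satisfies \eqref{integrated} and \eqref{conv}.
\end{theorem}

Both theorems are false without a bound on $R/\lambda_D$.

\begin{theorem}\label{thm:shell}
Let $N=1$ and $q_1=a_1=b=1$, so that $\lambda_D=1$. For every $\eta>0$ there is $R_\eta$ such that every ball of radius $R\geq R_\eta$ carries a smooth, time-independent Gaussian solution with $E\not\equiv0$ and $\|F-\mu\|_\infty\leq\eta$. It equals $\mu$ on $\gamma$, so it satisfies \eqref{BC} for every $\e$.
\end{theorem}

\begin{remark}
Condition \eqref{vessel} concerns only the wall. The data need not be small, continuous, symmetric, neutral or linearly stable. The initial plasma may be so dense that its own Debye length is far smaller than the vessel. The domain need not be convex.
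\end{remark}

\begin{remark}
The exponent in \eqref{rate} cannot be improved. Take $N=2$, $q_1=-q_2$, $a_1=a_2$, $b=0$ and equal data. Then free transport with $E=0$ is a solution. If $f_{i,0}\geq1$ for $|v|\leq1$, then $\int|f_i|\dd v\geq\mathrm{dist}(x,\p\Om)^3t^{-3}$ for large $t$.
\end{remark}

\begin{remark}
We do not treat the endpoint $\e=0$, which is the boundary condition of \cite{JK}, and we obtain the pointwise rate only for $\e=1$. We do not prove uniqueness. The number $3/4$ can be replaced by any number below $\sqrt{30/49}$; we do not know the optimal value.
\end{remark}

\noindent\textbf{Notations.} Constants may always depend on $\Om$, $q_i$ and $a_i$. We write $\|\cdot\|_p$ for the $L^p$-norm on $\Om$ or on $\Om\times\R^3$, and omit the measures when they are clear. We set $\langle v\rangle=(1+|v|^2)^{1/2}$, $Q=\max_i|q_i|$, $\rho_i=\int F_i\dd v$ and $J=\sum_iq_i\int vF_i\dd v$.

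\subsection{A virial estimate for the square root}
Near vacuum, the multiplier $x\cdot v$ excludes bound states, because the kinetic energy and the Coulomb virial $\int\sigma\,x\cdot E$ are both positive. This is the mechanism behind \cite{IR,Perthame}. Near a Maxwellian it seems to be lost. Applied to $f_i$, the multiplier produces $\iint|v|^2f_i$, which has no sign. Applied to $f_i^2$, it produces a cubic term, which dominates for large data.

We apply it instead to $g_i^2$, where
\begin{equation}\label{g}
g_i:=\sqrt{F_i}-\sqrt{a_i\mu},\qquad\text{so that}\qquad g_i^2=f_i-2\sqrt{a_i\mu}\,g_i.
\end{equation}
The square root is familiar from hydrodynamic limits \cite{SR} and from trace estimates \cite{Mischler2}. Its role here is algebraic. By \eqref{g} and the Poisson equation, the apparently cubic term $\sum_iq_i\iint(x\cdot E)g_i^2$ equals the Coulomb virial plus a term which is bilinear in $(E,g)$. The bulk terms of the nonlinear identity therefore reduce to a \textit{quadratic form}, and \eqref{vessel} makes this form positive.

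Define the entropy fluxes and the quantity to be controlled by
\[
\cD_\pm(t)=\sum_i\int_{\gamma_\pm}\Psi(F_i|a_i\mu)\,|n\cdot v|,\qquad\cX(t)=\|E\|_2^2+\sum_i\||v|g_i\|_2^2.
\]
It is convenient to allow any locally bounded $\ell_i(t,x)\geq0$ in the condition $F_i=\ell_i\mu$ on $\gamma_-$. We then speak of a solution \textit{with inflow $\ell$}.

\begin{proposition}\label{prop:virial}
Assume \eqref{vessel}. Let $F$ be a Gaussian solution with inflow $\ell$ such that, for some $\e\in(0,1]$,
\begin{equation}\label{contract}
\int_0^T\cD_-\leq(1-\e)\int_0^T\cD_+\qquad\text{for all }T>0.
\end{equation}
Then
\begin{equation}\label{main}
\cH(T)+\e\int_0^T\cD_+\leq\cH(0)\quad\text{for all }T>0,\qquad\int_0^\infty\cX\leq\frac C\e\big(1+\cH(0)\big).
\end{equation}
\end{proposition}

The constant does not depend on the Gaussian bound. Hence the estimate survives weak limits, and this gives Theorem \ref{thm:diffuse}.

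\subsection{An $L^\infty$-estimate of moments}
For $\e=1$, Proposition \ref{prop:virial} shows that $\|E(t)\|_\infty\to0$. The fluctuation may remain large on a set of slow particles, so we estimate the size of this set. Over a time $h$ with $h^2\|E\|_\infty\ll1$ the characteristics are almost straight, and only velocities $|v|\lesssim1/h$ avoid the wall. This leads to the following bound, which uses no derivative of the flow.

\begin{lemma}\label{lem:moment}
Let $\e=1$, and let $F$ be a Gaussian solution with $\sup_t\|f_i(t)\|_\infty\leq K'$. Let $0\leq\theta<1/2$ and $0<\kappa\leq1$. Suppose that $1\leq h\leq t$ and $Qh^2\sup_{[t-h,t]}\|E\|_\infty\leq\kappa$. Then for $1\leq p\leq\infty$,
\begin{equation}\label{moment}
\Big\|\int e^{\theta|v|^2}|f_i(t)|\dd v\Big\|_p\leq CK'h^{-3}+2(R+\kappa)I_{\theta,\kappa}\,|q_i|a_i\sup_{[t-h,t]}\|E\|_p.
\end{equation}
Here $I_{\theta,\kappa}<\infty$ depends only on $\theta$ and $\kappa$, and $I_{0,\kappa}\to1$ as $\kappa\to0$.
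\end{lemma}

With the largest admissible $h$, the first term is $O(t^{-3}+\|E\|_\infty^{3/2})$. The second term is a contraction for $p=2$, and elliptic regularity transfers the resulting decay to $p=\infty$.

\subsection{Steady states in large vessels}
The solutions of Theorem \ref{thm:shell} are BGK-type holes \cite{BGK} which depend on the angular momentum, as in \cite{NB}. We bend a one-dimensional hole into a large spherical shell and place the wall where the potential returns to zero.

\smallskip
Section \ref{sec:prelim} contains the preliminaries and the uniform bounds. Proposition \ref{prop:virial} and Theorem \ref{thm:diffuse} are proved in Section \ref{sec:virial}, Lemma \ref{lem:moment} and Theorem \ref{thm:rate} in Section \ref{sec:rate}, and Theorem \ref{thm:shell} in Section \ref{sec:shell}.

\section{Preliminaries}\label{sec:prelim}

We use the following standard facts on \eqref{P}. For $1<p<\infty$, we have $\|E\|_{W^{1,p}}\leq C_p\|\sigma\|_p$. If $\sigma$ is bounded, then $E$ is log-Lipschitz. The map $\sigma\mapsto E$ is compact on $L^1$, and it is bounded from $L\log L$ to $W^{1,1}$ (see \cite{CKS}). The first Dirichlet eigenvalue of $\Om$ is at least $\pi^2/R^2$, so
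\begin{equation}\label{poincare}
\|E\|_2\leq\frac R\pi\|\sigma\|_2.
\end{equation}
We also use the elementary inequalities
\begin{equation}\label{Psi}
(\sqrt z-\sqrt y)^2\leq\Psi(z|y)\leq C\Big(1+\ln^+\frac zy\Big)(\sqrt z-\sqrt y)^2,\qquad zw\leq\Psi(z|y)+y(e^w-1).
\end{equation}
The last one with $w=\langle v\rangle^2/4$, together with Jensen's inequality in $v$, gives
\begin{equation}\label{apriori}
\iint\big(\langle v\rangle^2+\ln^+F_i\big)F_i+\int_\Om\rho_i\ln^+\rho_i\leq C(1+\cH).
\end{equation}

\begin{lemma}[\cite{DL,Mischler1}; see also Section 4 of \cite{Mischler2}]\label{lem:trace}
Let $E\in L^1(0,T;W^{1,1}(\Om))$, and let $G\in L^\infty((0,T)\times\Om\times\R^3)$ solve $L_iG=0$ in distributions. Then $G\in C([0,T];L^1_{loc}(\bar\Om\times\R^3))$, and $G$ has a unique bounded trace on $\gamma$ such that \eqref{green} holds for $G$ and every continuous $\beta$.
\end{lemma}

Suppose in addition that $E$ is bounded and log-Lipschitz in $x$. Then the characteristics $\dot X=V$, $\dot V=q_iE(t,X)$ are unique and preserve the Lebesgue measure. The linear problem with bounded initial and incoming data has exactly one bounded solution, which is obtained by transporting the data along them. This is classical for Lipschitz fields \cite{BP}, and it extends by approximation and Lemma \ref{lem:trace}. It applies to every Gaussian solution. For such solutions \eqref{green} also holds with $\beta(z)=z$, $\sqrt z$ or $z\ln z$, and with $\zeta$ of polynomial growth in $v$.

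The next lemma is the relative entropy identity of \cite{BD}.

\begin{lemma}\label{lem:energy}
Every Gaussian solution with inflow $\ell$ satisfies
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\frac12\|E\|_2^2=-\int_\Om E\cdot J,\qquad\frac{\mathrm d}{\mathrm dt}\cH=\cD_--\cD_+.
\end{equation}
\end{lemma}

\begin{proof}
We have $\p_t\sigma=-\nabla\cdot J$ in $H^{-1}(\Om)$ and $\|E\|_2^2=\int\sigma\phi$. Since $\phi\in H^1_0$, this gives the first identity. Next, $L_i\Psi(F_i|a_i\mu)=q_i(E\cdot v)f_i$, and $\sum_iq_i\iint(E\cdot v)f_i=\int E\cdot J$. The second identity follows.
\end{proof}

Weak solutions with prescribed inflow were constructed in \cite{BenAbdallah}, and solutions with a bounded field in \cite{Bostan}. We need bounds which are uniform in time, so we give a proof. It combines the interpolation inequalities of \cite{LP} with a gain of one velocity moment of the type used in \cite{Perthame}.

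\begin{lemma}\label{lem:bounds}
Let $0<\theta<\theta'<1/2$, $0\leq F_{i,0}\leq Ke^{-\theta'|v|^2}$ and $0\leq\ell_i\leq K$. Then there is a global Gaussian solution with inflow $\ell$. Every such solution satisfies
\begin{equation}\label{bounds}
\|E(t)\|_\infty\leq C,\qquad F_i(t,x,v)\leq Ce^{-\theta|v|^2}\qquad\text{for }0\leq t\leq T.
\end{equation}
The constant depends on $K$, $\theta$, $\theta'$ and an upper bound for $\int_0^T\cD_-$, but not otherwise on $T$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We bound the field. Transport gives $F_i\leq K$. Let $m_k=\int\langle v\rangle^kF_i\dd v$ and $M_k=\int_\Om m_k$. Splitting the velocity integral at a radius and optimizing, we obtain
\begin{equation}\label{interp}
m_l\leq Cm_k^{(l+3)/(k+3)}\qquad\text{for }0\leq l\leq k.
\end{equation}
For $k\geq1$, consider $\zeta_k=\langle v\rangle^{k-1}(2R\langle v\rangle-x\cdot v)$. It satisfies
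\[
R\langle v\rangle^k\leq\zeta_k\leq3R\langle v\rangle^k,\qquad L_i\zeta_k\leq-\langle v\rangle^{k+1}+C(1+|E|)\langle v\rangle^{k-1}.
\]
The outgoing flux of $\zeta_kF_i$ is nonnegative and the incoming flux is bounded. By \eqref{interp} and Young's inequality,
\[
\frac{\mathrm d}{\mathrm dt}\iint\zeta_kF_i\leq-M_{k+1}+C\int_\Om(1+|E|)\,m_{k+1}^{\frac{k+2}{k+4}}+C\leq-\frac12M_{k+1}+C\int_\Om(1+|E|)^{\frac{k+4}2}.
\]
Since $M_{k+1}\geq(3R)^{-1}\iint\zeta_kF_i$, a bound on $\sup_t\|E\|_{(k+4)/2}$ gives a bound on $\sup_tM_k$ which is independent of $T$.

By \eqref{apriori} and \eqref{energy}, $M_2$ is bounded. So $\rho_i$ is bounded in $L^{5/3}$ and $E$ in $L^{15/4}$. Taking $k=3$, we bound $\rho_i$ in $L^2$ and $E$ in $L^6$. Taking $k=8$, we bound $\rho_i$ in $L^{11/3}$. Hence $\|E\|_\infty\leq e_0$ for some constant $e_0$.

\smallskip
\textbf{Step 2.} Suppose that a characteristic has speed larger than $2R+Qe_0$ at some time. Then it cannot remain in $\Om$ for a unit time, either forward or backward. So along any piece of a characteristic inside $\Om$, either the speed is at most $2R+Qe_0$ throughout, or the piece lasts for a time at most $2$. In both cases the speed varies by at most $2R+2Qe_0$. Following the characteristic back to the data gives the second bound in \eqref{bounds}.

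\smallskip
\textbf{Step 3.} For existence, fix $\delta>0$ and $T>0$, and replace \eqref{P} by $\phi=(-\Delta)^{-1}e^{2\delta\Delta}\sigma$, where $\Delta$ is the Dirichlet Laplacian. Given a potential in $C([0,T];C^2(\bar\Om))$, solve the linear equations \eqref{V} with inflow $\ell$ and compute the new potential.

The masses are bounded independently of the given potential, so this map sends the whole space into a ball. On that ball, Step 2 bounds $J$. Then $\p_t\sigma=-\nabla\cdot J$ shows that the image of the ball is bounded in $\mathrm{Lip}([0,T];C^3(\bar\Om))$. The map is continuous, by weak-$*$ compactness and uniqueness for the linear problem. Schauder's theorem gives a fixed point $(F^\delta,\phi^\delta)$.

Lemma \ref{lem:energy} holds for it, with $\int\sigma^\delta\phi^\delta\geq0$ in place of $\|E\|_2^2$, and $e^{2\delta\Delta}$ is a contraction on each $L^p$. Hence Steps 1 and 2 hold uniformly in $\delta$. In particular $\phi^\delta$ is bounded in $L^\infty_tW^{2,4}_x$ and Lipschitz in time with values in $H^1_0$. Along a subsequence, $E^\delta$ converges uniformly, while $F^\delta$ and its traces converge weakly-$*$. By Lemma \ref{lem:trace}, the limit is a Gaussian solution with inflow $\ell$. A diagonal argument lets $T\to\infty$.
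\end{proof}

\section{Weighted $L^2$-Estimates of the Square Root}\label{sec:virial}

We first prove the main estimate, and then pass to the limit in it to obtain Theorem \ref{thm:diffuse}.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:virial}}]
The first inequality in \eqref{main} follows from \eqref{energy} and \eqref{contract}. In particular
\begin{equation}\label{fluxes}
\int_0^\infty(\cD_++\cD_-)\leq\frac2\e\cH(0).
\end{equation}

\smallskip
\textbf{Step 1.} Since $L_i\sqrt{F_i}=0$ and $L_i\sqrt\mu=-\frac12q_i(E\cdot v)\sqrt\mu$, we have
\[
L_i(g_i^2)=q_i(E\cdot v)\sqrt{a_i\mu}\,g_i.
\]
This holds in the sense of \eqref{green}, because $g_i^2=F_i-2\sqrt{a_i\mu}\sqrt{F_i}+a_i\mu$. For a small $\nu>0$, to be chosen below, we multiply by
\[
\zeta=x\cdot v-\frac\nu2|v|^2\leq\frac{R^2}{2\nu}
\]
and integrate. In the term $q_i(E\cdot\nabla_v\zeta)g_i^2$ we substitute \eqref{g}. This gives
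\begin{multline}\label{id1}
\frac{\mathrm d}{\mathrm dt}\iint\zeta g_i^2+\int_\gamma\zeta g_i^2\{n\cdot v\}\\
=\||v|g_i\|_2^2+q_i\iint E\cdot(x-\nu v)f_i+q_i\iint\sqrt{a_i\mu}\,g_i\,E\cdot(\zeta v-2\nabla_v\zeta).
\end{multline}

By \eqref{neutral}, $\sum_iq_i\int f_i\dd v=\sigma$. So the middle terms on the right add up to $\int\sigma\,x\cdot E-\nu\int E\cdot J$. The second of these integrals is given by \eqref{energy}. For the first we use the Pohozaev identity, which is valid because $\phi\in H^2\cap H^1_0$:
\[
\int_\Om\sigma\,x\cdot E=\int_\Om\Delta\phi\;x\cdot\nabla\phi=\frac12\|E\|_2^2+\frac12\int_{\p\Om}(x\cdot n)|E|^2\geq\frac12\|E\|_2^2.
\]
Define
\begin{gather*}
\mathcal V=\sum_i\iint\zeta g_i^2-\frac\nu2\|E\|_2^2,\qquad\mathcal B=\sum_i\int_\gamma\zeta g_i^2\{n\cdot v\},\\
\mathcal C=\sum_iq_i\iint\sqrt{a_i\mu}\,g_i\,E\cdot(\zeta v-2\nabla_v\zeta).
\end{gather*}
Summing \eqref{id1} over $i$, we arrive at
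\begin{equation}\label{id2}
\frac{\mathrm d}{\mathrm dt}\mathcal V+\mathcal B\geq\sum_i\||v|g_i\|_2^2+\frac12\|E\|_2^2+\mathcal C.
\end{equation}

\smallskip
\textbf{Step 2.} We show that the right side of \eqref{id2} controls $\cX$. For $\nu=0$,
\[
E\cdot(\zeta v-2\nabla_v\zeta)=(x\cdot v)(E\cdot v)-2x\cdot E.
\]
In three dimensions $\int|v|^{-2}\mu=1$ and $\int|v|^2\mu=3$. For $\omega$ in the unit sphere, the average of $(x\cdot\omega)(E\cdot\omega)$ is $\frac13x\cdot E$, and the average of its square is $\frac1{15}\{|x|^2|E|^2+2(x\cdot E)^2\}$. Therefore
\[
\int_{\R^3}\big\{(x\cdot v)(E\cdot v)-2x\cdot E\big\}^2\frac{\mu}{|v|^2}\dd v=\frac15|x|^2|E|^2+\frac{46}{15}(x\cdot E)^2\leq\frac{49}{15}R^2|E|^2.
\]
The terms containing $\nu$ add at most $C\nu|E|$ to the norm in $L^2(|v|^{-2}\mu\dd v)$. The Cauchy--Schwarz inequality in $(x,v)$, and then in $i$, gives
\[
|\mathcal C|\leq\Lambda\|E\|_2\Big(\sum_i\||v|g_i\|_2^2\Big)^{1/2},\qquad\Lambda=\frac{\sqrt{49/15}\,R+C\nu}{\lambda_D}.
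\]
By \eqref{vessel}, $\frac{49}{15}R^2\lambda_D^{-2}\leq\frac{147}{80}<2$. We fix $\nu$ so small that $\Lambda^2<2$. Then the form $y^2+\frac12z^2-\Lambda yz$ is positive definite. So for some $c>0$,
\begin{equation}\label{id3}
c\,\cX\leq\frac{\mathrm d}{\mathrm dt}\mathcal V+\mathcal B.
\end{equation}

\smallskip
\textbf{Step 3.} On $\gamma_+$ we use $\zeta\leq R^2/(2\nu)$ and $g_i^2\leq\Psi(F_i|a_i\mu)$. On $\gamma_-$ we have $g_i^2=(\sqrt{\ell_i}-\sqrt{a_i})^2\mu\leq\Psi(\ell_i|a_i)\mu$, and $\mu$ absorbs the growth of $\zeta$. Since $\cD_-=c_\mu^{-1}\sum_i\int_{\p\Om}\Psi(\ell_i|a_i)$, we conclude that
\[
\mathcal B\leq C(\cD_++\cD_-).
\]
The upper bound on $\zeta$ also gives $\mathcal V(T)\leq C\cH(T)\leq C\cH(0)$. Finally, $g_i^2\leq F_i+a_i\mu$ and \eqref{apriori} give $-\mathcal V(0)\leq C(1+\cH(0))$. Integrating \eqref{id3} and using \eqref{fluxes}, we obtain the second inequality in \eqref{main}.
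\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:diffuse}}]
\textbf{Step 1.} The measure $c_\mu\mu\{n\cdot v\}\dd v$ is a probability on $\{n\cdot v>0\}$. Jensen's inequality, in the manner of Darroz\`es and Guiraud, gives
\begin{equation}\label{DG}
\Psi\big(\e a_i+(1-\e)j_i\,\big|\,a_i\big)\leq(1-\e)\Psi(j_i|a_i)\leq(1-\e)c_\mu\int_{n\cdot v>0}\Psi(F_i|a_i\mu)\{n\cdot v\}\dd v.
\end{equation}
So every Gaussian solution of \eqref{V}--\eqref{BC} satisfies \eqref{contract}, and hence \eqref{integrated}.

\smallskip
\textbf{Step 2.} We construct approximate solutions for general data. Let $m\geq\max_ia_i$ be an integer, and put $\tilde F_i=a_i\mu+e^{\Delta/m}f_{i,0}\geq0$, where the Dirichlet heat semigroup acts in $x$. This does not increase the free energy, by Jensen's inequality and because the semigroup contracts $H^{-1}$. Moreover, $\tilde F_i$ is bounded by an integrable function of $v$ alone. Thus $\min(\tilde F_i,K\mu)\to\tilde F_i$ in $L^\infty_xL^1_v$ as $K\to\infty$. For $K\geq a_i$ this truncation does not increase the entropy. Choosing $K=K_m$ large, we obtain data with
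\[
0\leq F^m_{i,0}\leq K_m\mu,\qquad F^m_{i,0}\to F_{i,0}\ \text{ in }L^1,\qquad\cH^m(0)\leq\cH(0)+1/m.
\]

We apply Lemma \ref{lem:bounds} on successive time intervals of length $1/m$, with the inflow
\[
\ell^m_i(t)=a_i\ \text{ for }t<\tfrac1m,\qquad\ell^m_i(t)=\e a_i+(1-\e)\min\big(j^m_i(t-\tfrac1m),m\big)\ \text{ for }t\geq\tfrac1m.
\]
This yields a global Gaussian solution $F^m$. Since $\Psi(\min(j,m)|a_i)\leq\Psi(j|a_i)$, the argument of \eqref{DG} shows that $F^m$ satisfies \eqref{contract}. Hence \eqref{main} holds uniformly in $m$.

\smallskip
\textbf{Step 3.} We pass to the limit along a subsequence, following the scheme of \cite{Mischler2}. By the entropy bounds in \eqref{main}, the functions $F^m_i$ and their outgoing traces are weakly precompact in $L^1$ on bounded time intervals. For the traces the measure is $|n\cdot v|\dd S\dd v\dd t$. Call the limits $F_i$. Then $j^m_i\rightharpoonup j_i$ weakly in $L^1$. By equi-integrability, $\ell^m_i\rightharpoonup\e a_i+(1-\e)j_i$. So the incoming traces also converge weakly, and \eqref{BC} holds.

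Both $\sigma^m$ and $J^m$ are bounded in $L^\infty_tL^1_x$, and $\p_t\sigma^m=-\nabla\cdot J^m$. Therefore $E^m\to E$ in $C_{loc}([0,\infty);L^1)$, and \eqref{P} holds. By convexity, $\cH(t)\leq\cH(0)$ for a.e.\ $t$, and \eqref{integrated} holds. By \eqref{apriori}, $E\in L^\infty_tW^{1,1}_x$.

For $k\in\mathbb N$, let $G_{i,k}$ be the weak-$*$ limit of $\min(F^m_i,k)$, in the interior and on $\gamma$. It is a bounded solution of $L_iG_{i,k}=0$, with these traces and with initial value $\min(F_{i,0},k)$. By Lemma \ref{lem:trace}, $\beta(G_{i,k})$ satisfies \eqref{green}. As $k\to\infty$, equi-integrability shows that $G_{i,k}$ increases to $F_i$, in the interior and on $\gamma$. By \eqref{apriori}, the interior convergence holds in $L^\infty_tL^1_{x,v}$. Together with the bound on the kinetic energy, this gives $F_i\in C([0,\infty);L^1)$. Fatou's lemma extends $\cH(t)\leq\cH(0)$ to all $t$. Dominated convergence gives \eqref{green} for $F_i$. Thus $F$ is a renormalized solution.

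\smallskip
\textbf{Step 4.} We prove \eqref{conv} for any renormalized solution which satisfies \eqref{integrated} and has bounded $\cH$. Let $\beta$ be bounded and continuous, and let $\zeta\in C^1_c(\Om\times\R^3)$. By \eqref{green} and the $L^2$-bound on $E$, the function $t\mapsto\iint\beta(F_i(t))\zeta$ is Lipschitz on $[0,\infty)$. By \eqref{integrated}, $F_i(t+\cdot)\to a_i\mu$ locally in measure as $t\to\infty$. Hence
\[
\iint\beta(F_i(t))\zeta\to\iint\beta(a_i\mu)\zeta,
\]
and by density this holds for all $\zeta\in L^1$. Using it for $\beta=\arctan$ and for $\beta=\arctan^2$, we find that $\arctan F_i(t)\to\arctan(a_i\mu)$ in $L^2_{loc}$. By \eqref{apriori} and Vitali's theorem, $f_i(t)\to0$ in $L^1$. Then $E(t)\to0$ in $L^1$. Interpolation with the $L^2$-bound completes the proof.
\end{proof}

\section{$L^\infty$-Estimates of Moments}\label{sec:rate}

In this section $\e=1$. The fluctuation then solves
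\begin{equation}\label{fluct}
L_if_i=q_ia_i(E\cdot v)\mu,\qquad f_i|_{\gamma_-}=0.
\end{equation}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:moment}}]
\textbf{Step 1.} Let $(X_r,V_r)$ be the position and velocity at time $t-r$ of the characteristic through $(t,x,v)$. Let $A_r$ be the set of $(x,v)$ for which this characteristic stays in $\Om$ during $[t-r,t]$.

Let $0<r\leq h$ and $(x,v)\in A_r$. During $[t-r,t]$ the mean velocity has modulus at most $2R/r$, and the velocity varies by at most $Qh\sup\|E\|_\infty\leq\kappa/h$. Hence
\begin{equation}\label{slow}
|V_r-v|\leq\frac\kappa h,\qquad\max(|v|,|V_r|)\leq\frac{2R+\kappa}r\qquad\text{on }A_r.
\end{equation}
Integrating \eqref{fluct} along the characteristic, we have almost everywhere
\begin{equation}\label{duhamel}
|f_i(t,x,v)|\leq K'\mathbf 1_{A_h}+|q_i|a_i\int_0^h\mathbf 1_{A_r}|E(t-r,X_r)|\,|V_r|\mu(V_r)\dd r.
\end{equation}
By \eqref{slow} and $h\geq1$, we have $\int e^{\theta|v|^2}\mathbf 1_{A_h}\dd v\leq Ch^{-3}$ for every $x$. This accounts for the first term in \eqref{moment}.

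\smallskip
\textbf{Step 2.} Define
\begin{gather*}
T_r\varphi(x)=\int\mathbf 1_{A_r}\varphi(X_r)\,e^{\theta|v|^2}|V_r|\mu(V_r)\dd v,\\
\varpi(v)=e^{\theta(|v|+\kappa)^2}\sup_{|w-v|\leq\kappa}\mu(w),\qquad I_{\theta,\kappa}=\int_{\R^3}\varpi,\\
k(r)=\int_{|v|\leq(2R+\kappa)/r}\Big(|v|+\frac\kappa h\Big)\varpi(v)\dd v.
\end{gather*}
Clearly $I_{\theta,\kappa}$ has the stated properties. By \eqref{slow}, on $A_r$ the weight $e^{\theta|v|^2}|V_r|\mu(V_r)$ is bounded both by $(|v|+\kappa/h)\varpi(v)$ and by $(|V_r|+\kappa/h)\varpi(V_r)$.

The first bound gives $\|T_r\|_{L^\infty\to L^\infty}\leq k(r)$. The map $(x,v)\mapsto(X_r,V_r)$ is injective and preserves the measure, so the second bound gives $\|T_r\|_{L^1\to L^1}\leq k(r)$. By interpolation, $\|T_r\|_{L^p\to L^p}\leq k(r)$ for all $p$. Finally,
\[
\int_0^hk(r)\dd r=\int_{\R^3}\min\Big(h,\frac{2R+\kappa}{|v|}\Big)\Big(|v|+\frac\kappa h\Big)\varpi(v)\dd v\leq2(R+\kappa)I_{\theta,\kappa}.
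\]
Minkowski's inequality in \eqref{duhamel} now proves \eqref{moment}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rate}}]
We may assume $K\geq\max_ia_i$. Existence follows from Lemma \ref{lem:bounds} with $\ell_i=a_i$. Consider any Gaussian solution. Since $\cD_-=0$, the bounds \eqref{bounds} hold uniformly in time. This already gives \eqref{rate} on bounded time intervals. All constants below depend on the data only through $K$ and $\theta'$.

\smallskip
\textbf{Step 1.} We show that the field tends to zero uniformly. Since $F_i\leq K$, \eqref{Psi} gives $\Psi(F_i|a_i\mu)\leq C\langle v\rangle^2g_i^2$. Since $g_i$ is bounded, $\|g_i\|_2^2\leq Cr^3+r^{-2}\cX$ for every $r>0$. Consequently
\[
\cH\leq C(\cX+\cX^{3/5}).
\]
By Proposition \ref{prop:virial}, $\cX\leq C/t$ at some time in $[0,t]$. By \eqref{energy}, $\cH$ is nonincreasing. Hence
\[
\|E(t)\|_2^2\leq2\cH(t)\leq Ct^{-3/5}\qquad\text{for }t\geq1.
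\]
Put $e_p(t)=\sup_{s\geq t}\|E(s)\|_p$. The field is bounded in $W^{1,4}$, so interpolation gives
\begin{equation}\label{small}
e_\infty(t)\leq Ct^{-c}\qquad\text{for }t\geq1\text{ and some }c>0.
\end{equation}

\smallskip
\textbf{Step 2.} By \eqref{vessel}, $2R^2/(\pi\lambda_D^2)\leq9/(8\pi)<1/2$. We can therefore fix $\kappa$ such that
\[
\frac{2R(R+\kappa)I_{0,\kappa}}{\pi\lambda_D^2}\leq\frac12.
\]
Let $\alpha=(3/4)^{1/3}$, and define
\[
h(t)=\min\Big\{(1-\alpha)t,\ \Big(\frac{\kappa}{Qe_\infty(\alpha t)}\Big)^{1/2}\Big\},\qquad S(t)=h(t)^{-3}\leq C\big(t^{-3}+e_\infty(\alpha t)^{3/2}\big).
\]
By \eqref{small}, $h(t)\geq1$ for large $t$. For such $t$, Lemma \ref{lem:moment} applies with $h=h(t)$ at every time $s\geq t$, and $[s-h,s]\subset[\alpha t,\infty)$. Taking $\theta=0$, multiplying by $|q_i|$ and summing, we get
\[
\sup_{s\geq t}\|\sigma(s)\|_p\leq CS(t)+\frac{2(R+\kappa)I_{0,\kappa}}{\lambda_D^2}\,e_p(\alpha t).
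\]
We combine this with \eqref{poincare}, with $\|E\|_4\leq C\|\sigma\|_2$, and with $\|E\|_\infty\leq C\|\sigma\|_4$. The result is
\[
e_2(t)\leq C_1S(t)+\tfrac12e_2(\alpha t),\quad e_4(t)\leq C_1S(t)+C_1e_2(\alpha t),\quad e_\infty(t)\leq C_1S(t)+C_1e_4(\alpha t).
\]

\smallskip
\textbf{Step 3.} Let $\tau=1/(8C_1)$ and $Z=e_2+\tau e_4+\tau^2e_\infty$. The last three inequalities give
\[
Z(t)\leq Ct^{-3}+Ce_\infty(\alpha t)^{3/2}+\tfrac58e_2(\alpha t)+\tfrac18\tau e_4(\alpha t).
\]
By \eqref{small}, there is $t_0$ such that the second term on the right is at most $\frac58\tau^2e_\infty(\alpha t)$ for $t\geq t_0$. Thus $Z(t)\leq Ct^{-3}+\frac58Z(\alpha t)$. Since $\alpha^3=3/4$, this means that
\[
t^3Z(t)\leq C+\tfrac56(\alpha t)^3Z(\alpha t)\qquad\text{for }t\geq t_0.
\]
The function $Z$ is bounded, so iteration shows that $t^3Z(t)$ is bounded. Hence $e_\infty(t)\leq Ct^{-3}$ and $S(t)\leq Ct^{-3}$ for large $t$. One more application of Lemma \ref{lem:moment}, with $p=\infty$ and the given $\theta$, proves \eqref{rate}.
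\end{proof}

\section{Steady States in Large Vessels}\label{sec:shell}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:shell}}]
We look for a radial potential $\phi=-u(r)$, where $r=|x|$. Let $\Phi(u)=e^u-1-u$.

\smallskip
\textbf{Step 1.} We first construct a one-dimensional hole. Choose a nonzero $\chi\in C^\infty_c((1,2))$ with $0\leq\chi\leq\min\{\eta/2,(2\pi)^{-3/2}e^{-2}\}$, and put $\bar\chi=\int\chi$. For $\delta>0$, let $\Gamma:\R\to[0,1]$ be smooth, with $\Gamma=1$ on $(-\infty,-2\delta]$ and $\Gamma=0$ on $[-\delta,\infty)$. Define
\[
\mathcal N(z)=2\pi\int_\R\Gamma\Big(\frac{\xi^2}2-z\Big)\dd\xi,\qquad\mathcal P(z)=\int_0^z\mathcal N,\qquad W=\Phi-\bar\chi\,\mathcal P.
\]
The function $\mathcal N$ is smooth and nonnegative. It vanishes for $z\leq\delta$, and $\mathcal N(z)\geq4\pi\sqrt{2(z-2\delta)}$ for $z\geq2\delta$.

Since $\Phi(u)=O(u^2)$, we can choose $u_1\in(0,1)$ small with $e^{u_1}-1\leq\eta/2$, and then $\delta$ small, so that $W(u_1)<0$. We next multiply $\chi$ by a number slightly less than $1$. By Sard's theorem we may arrange that $\bar\chi$ is a regular value of $\Phi/\mathcal P$ on $\{\mathcal P>0\}$, while keeping $W(u_1)<0$. The first positive zero $u_*$ of $W$ then lies in $(\delta,u_1)$, and $W'(u_*)<0$.

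Hence the equation $U''=W'(U)$ has a positive even solution with $U(0)=u_*$ and $U'^2=2W(U)$. It decreases to $0$ on $(0,\infty)$, with $U'<0$ there. Fix $d>0$ such that $U(d)=\delta/2$.

\smallskip
\textbf{Step 2.} Let $r_0$ be large. The quantities $H=\frac12|v|^2-u(r)$ and $s=|x\wedge v|^2/(2r_0^2)$ are constant along characteristics. We take
\begin{equation}\label{ansatz}
F=\mu e^{u}-\mathbf 1_{|r-r_0|<d}\;\chi(s)\,\Gamma(H-s).
\end{equation}
Where the second term is nonzero we have $H<s<2$, so $\mu e^u=(2\pi)^{-3/2}e^{-H}\geq\chi(s)$. Thus $F\geq0$.

Let $\xi$ be the radial velocity, and put $z_s(r)=u(r)+s-sr_0^2/r^2$. Then $H-s=\frac12\xi^2-z_s(r)$. After integration in the tangential angle, $\mathrm dv=2\pi r_0^2r^{-2}\dd\xi\dd s$. So the Poisson equation becomes
\begin{equation}\label{ode}
u''+\frac2ru'=e^u-1-D,\qquad D=\mathbf 1_{|r-r_0|<d}\,\frac{r_0^2}{r^2}\int\chi(s)\,\mathcal N(z_s(r))\dd s.
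\end{equation}

In the ball $\{r\leq r_0-d\}$, let $u$ be the unique solution of $\Delta u=e^u-1$ with boundary value $\delta/2$. It is radial, positive and increasing in $r$, and it depends continuously on $r_0$. As $r_0\to\infty$, the functions $u(r_0+\cdot)$ are precompact in $C^1_{loc}((-\infty,-d])$. Any limit is a nonnegative nondecreasing solution of $u''=e^u-1$ with value $\delta/2$ at $-d$. Such a solution tends to $0$ at $-\infty$ and satisfies $u'^2=2\Phi(u)$, so it equals $U$.

We continue $u$ beyond $r_0-d$ by solving \eqref{ode}. By continuous dependence, $u(r_0+\cdot)\to U$ in $C^1([-d,d])$. Hence, for large $r_0$:
\begin{itemize}
\item $0<u<u_1$ on $[0,r_0+d]$, and $(ru)'<0$ at $r=r_0+d$;
\item $z_s<\delta$ near $r=r_0\pm d$, for all $s\in[1,2]$.
\end{itemize}
By the second property, the last term of \eqref{ansatz} vanishes near $r=r_0\pm d$. So $F$ is smooth and solves the stationary Vlasov equation.

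\smallskip
\textbf{Step 3.} We show that $u$ reaches zero at a finite radius. Put $w=ru$ and $\mathcal Q=\frac12w'^2-r^2\Phi(u)$. By \eqref{ode}, $w''=r(\Phi'(u)-D)$. As long as $u\geq0$, it follows that
\begin{equation}\label{Q}
\mathcal Q'=r\big\{u\Phi'(u)-2\Phi(u)\big\}-rw'D\geq-rw'D,
\end{equation}
because $u\Phi'-2\Phi=\sum_{k\geq3}(k-2)u^k/k!$.

We have $z_s'=u'+2sr_0^2/r^3$. Since $\mathcal P(z_s)$ vanishes at $r_0\pm d$, the integral of $z_s'\,\mathcal N(z_s)$ over $(r_0-d,r_0+d)$ is zero. Therefore
\begin{align*}
-\int_{r_0-d}^{r_0+d}rw'D\dd r&=-r_0^2\int\chi(s)\int_{r_0-d}^{r_0+d}\Big(u'+\frac ur\Big)\mathcal N(z_s)\dd r\dd s\\
&=r_0^2\int\chi(s)\int_{r_0-d}^{r_0+d}\Big(\frac{2sr_0^2}{r^2}-u\Big)\frac{\mathcal N(z_s)}r\dd r\dd s.
\end{align*}
This is nonnegative for large $r_0$, since $s\geq1$ and $u<1$.

By \eqref{Q}, we have $\mathcal Q(r)\geq\mathcal Q(0)=\frac12u(0)^2$ for $r\geq r_0+d$, as long as $u\geq0$. In this range $|w'|\geq u(0)>0$, and $w'$ is initially negative. So $w$ decreases at a rate at least $u(0)$, and it vanishes transversally at some radius $R(r_0)>r_0+d$.

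In the ball of radius $R(r_0)$, the pair $(F,\phi)$ solves \eqref{V} and \eqref{P}, with $F=\mu$ on $\gamma$ and $E\not\equiv0$. Since $0\leq u<u_1$, we have $|F-\mu|\leq e^{u_1}-1+\sup\chi\leq\eta$. Finally, $R(r_0)$ is continuous by transversality and tends to infinity with $r_0$. It therefore takes every sufficiently large value.
\end{proof}

\end{document}
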